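\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\div{\operatorname{div}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Reg{\operatorname{Reg}}
\def\ep{\varepsilon}
\def\real{{\mathbb R}}
\def\HH{{\mathcal H}}
\def\MM{{\mathcal M}}
\def\QQ{{\mathcal Q}}
\def\BB{{\mathcal B}}
\def\WW{{\mathcal W}}
\def\mm{{\mathfrak m}}
\def\ii{{\mathrm i}}
\def\II{{\mathrm{II}}}

\begin{document}
\title[A priori estimates for the thin free boundary]
{Sharp a priori estimates for the free boundary in lower dimensional
obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a regularity estimate for the whole free boundary of the thin
obstacle problem in $\real^n$, with no restriction on the frequency of its
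points. For every $k$ and every $s>n-3$, the free boundary is covered, up to
an $\HH^s$-null set, by graphs of radii $r_j$ with unit $C^k$ norm at their
own scale. The sum $\sum r_j^s$ is bounded in terms of $n,k,s$ and the
frequency of the solution in the unit ball. Hence the curvature of the regular
part is bounded a priori in $L^p$ for every $p<1$. Both ranges are optimal.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the size and the curvature of the smooth pieces that make
up the free boundary in the thin obstacle problem. We ask the following.
\begin{quote}
A function $u$ in the unit ball of $\real^n$, $n\ge3$, minimizes the Dirichlet
integral under the constraint $u\ge0$ on a hyperplane. All we know about $u$
is a bound for its Almgren frequency.
\begin{itemize}
\item[a)] How many smooth graphs, and how small, are needed to cover the free
boundary?
\item[b)] How large can the curvature of the free boundary be?
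\end{itemize}
\end{quote}

The minimization problem is the scalar model of Signorini's contact problem,
and it is the local form of the obstacle problem for the half Laplacian
(see \cite{Fe1}).

Athanasopoulos, Caffarelli and Salsa \cite{ACS} proved that near a
\emph{regular} point, that is, a point of frequency less than $2$, the free
boundary is a $C^{1,\alpha}$ graph. The graph is in fact smooth \cite{DS} and
analytic \cite{KPS}. These results give no control on the size of the
neighborhood. Moreover, points of higher frequency may fill the whole free
boundary. Points of integer frequency are studied in \cite{GP}, \cite{CSV},
\cite{SY}, \cite{Fe2}, and frequencies that do not occur in the plane are
constructed in \cite{FSa}.

Two general results hold at all frequencies. Focardi and Spadaro \cite{FoS}
proved that the free boundary is rectifiable, with locally finite
$(n-2)$-dimensional Minkowski content. Franceschini and Serra \cite{FSe}
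covered it, outside a set of dimension $n-3$, by countably many $C^{1,1}$
manifolds. Their theorem, which is the closest to ours, does not bound the
number, the sizes or the norms of these manifolds.

Here we answer a) and b). For every $k$ and every $s>n-3$ we cover the free
boundary in $B_{1/2}$, up to an $\HH^s$-null set, by graphs of radii $r_j$,
each with $C^k$ norm at most one after rescaling to unit size, so that
$$\sum_j r_j^s\le C$$
(Theorem~\ref{thm:main}). It follows that the second fundamental form of the
regular set satisfies
$$\int_{\Reg(u)\cap B_{1/2}}|\nabla^l\II|^{p/(l+1)}\,d\HH^{n-2}\le C
\qquad\text{for all } l\ge0,\ 0<p<1$$
(Corollary~\ref{cor:curv}). The constants depend on $u$ only through the
frequency bound. We know of no earlier estimate of this kind for any $p>0$.

The main step is a version of the theorem of \cite{ACS} for two-dimensional
profiles of arbitrary frequency $\mu$ (Theorem~\ref{thm:sheets}). If $u$ is
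close to such a profile, its free boundary lies on $2\mu-2$ graphs with small
$C^k$ norm, outside a set of small $s$-dimensional Hausdorff content.

An example shows that the exceptional set is needed, and that the estimates
fail for $s=n-3$ and for $p=1$. We do not decide whether the endpoint
quantities are finite for each individual solution.

The difficulty is that sheets of the free boundary can run side by side at an
arbitrarily small distance. So the radius in which the free boundary is a
single graph obeys no integral bound, and a cluster of sheets has to be
followed over lengths far greater than its width. We attach a defect to each
cluster. Either the defect decays faster than any power of the length, or the
cluster splits or disappears, and the latter can happen only a bounded number
of times.

Several ideas are borrowed. The use of Taylor polynomials on small cubes to
count pieces is Yomdin's \cite{Y}. An alternative between fast decay and
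concentration near a set of lower dimension appears in \cite{FSe}, and to all
orders in \cite{FZ} for the classical obstacle problem. Clusters are counted
with Lewy's holomorphic square of the gradient (see \cite[Section~2]{ACS}).
The final covering argument is a quantitative stratification in the manner of
\cite{CN} and \cite{FoS}.

\section{Setting of the problem and known facts}

Let $d=n-2$. We write $x=(y,z)$ with $y\in\real^d$ and $z=x_{n-1}+\ii x_n$,
and $\Pi=\{x_n=0\}$. A \emph{solution} is a continuous superharmonic function
$u\in H^1$, even in $x_n$, nonnegative on $\Pi$ and harmonic outside
$\Lambda(u)=\Pi\cap\{u=0\}$. The free boundary $F(u)$ is the boundary of
$\Lambda(u)$ relative to $\Pi$. The facts below can be found in \cite{Fe1}.

If $u$ and $v$ are solutions, $|u-v|$ is subharmonic. By \cite{AC},
\begin{equation}\label{eq:opt}
\|u\|_{C^{1,1/2}(B_{1/2}\cap\{x_n\ge0\})}\le C\|u\|_{L^2(B_1)}.
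\end{equation}
Derivatives on $\Pi$ are taken from above. Tangential derivatives vanish on
$\Lambda(u)$, the gradient vanishes on $F(u)$, and $-\Delta u$ is the measure
on $\Pi$ with density $2|u_{x_n}|$. We often combine \eqref{eq:opt} with
interpolation: if two functions are bounded in $C^{1,1/2}$ and differ by at
most $e$, their gradients differ by at most $Ce^{1/3}$.

For $x\in\Pi$ the frequency
$$D(x,r)=r\int_{B_r(x)}|\nabla u|^2\Big/\int_{\partial B_r(x)}u^2$$
is nondecreasing in $r$. If it equals $\lambda$ for all small $r$, then $u$ is
homogeneous of degree $\lambda$ about $x$. On $F(u)$ one has
$D(x,0+)\ge\frac32$. The set $\Reg(u)$ where equality holds is open in $F(u)$
and is a smooth hypersurface of $\Pi$ (\cite{ACS}, \cite{DS}, \cite{KPS}).

Let $\MM=\{2j-\frac12,\,2j,\,2j+1: j=1,2,\dots\}$. For $\mu\in\MM$ and
$\Im z\ge0$ put
$$p_\mu(z)=-\Im z^\mu\quad\text{if $\mu$ is odd},\qquad
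p_\mu(z)=\Re z^\mu\quad\text{otherwise},$$
and extend evenly. The nonzero homogeneous solutions in two variables, of
degree greater than one, are the positive multiples of $p_\mu(z)$ and
$p_\mu(-\bar z)$. At a real point $z\ne0$, either $p_\mu=|z|^\mu$, or
$p_\mu=0$ and $\partial_{x_n}p_\mu=-\mu|z|^{\mu-1}$.

\section{Configurations of sheets and the linear problem}

In Sections 3--7 we fix $\mu\in\MM$, an integer $k\ge2$ and $s\in(d-1,d)$, and
$u$ is a solution in $B_4$ with $|u-p_\mu|\le1$. Set
\begin{gather*}
m=2\mu-2,\qquad s_0=\frac{s+d-1}2,\qquad \nu=\frac1{20\mu k},\qquad
\sigma_0=\frac1{8\mu},\qquad \sigma_1=\frac{\sigma_0}{64\mu},\\
N_1=20\mu(m^2+m+1),\qquad N_2=4mN_1+\mu+4 .
\end{gather*}
We use small constants $\eta_0,\kappa,\ep$ depending only on $n,\mu,k,s$, with
$1/\ep$ an integer, and we put $K=d/\ep^2$. A large power of two, $M$, is
chosen next. The \emph{accuracy} $\delta$ is small in terms of all of these,
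and
$$\theta=\delta^\kappa,\qquad L=\log(1/\delta).$$
Constants $c,C$ may depend on the fixed parameters, but not on $\delta$ or $u$.
The symbol $o(1)$ refers to $\delta\to0$. An exponent $N$ depends only on $n$
and $\mu$.

For a cube $Q\subset\real^d$, let $y_Q$ be its center, $\ell(Q)$ its side and
$tQ$ its concentric dilate, and let $\Omega(Q)=Q\times\{|z|<1\}$. We consider
dyadic cubes with $9Q\subset\{|y|<5/2\}$.

A \emph{sheet} consists of a polynomial $\gamma_i(y)$ of degree less than $K$,
a degree $\mu_i\in\MM$, a width $w_i>0$, and a choice of sign in
$g_i=\pm(1+|\nabla\gamma_i|^2)^{1/2}$. We put $m_i=2\mu_i-2$, $p_i=p_{\mu_i}$
and $\rho_i=w_i/\theta$. Near the sheet we use the coordinate $\zeta$ given by
$$z=\gamma_i(y)+w_i\big(g_i(y)\Re\zeta+\ii\Im\zeta\big).$$
We write $T_i(R)$ for the tube $\{|\zeta|<R\}$, and
$V_i(y,\zeta)=V(y,z)/\delta$ for any function $V$. A sheet is \emph{even} if
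$\mu_i$ is an even integer.

A \emph{configuration of accuracy $\delta$ over $Q$} is a list of sheets,
possibly empty, with $\sum m_i\le m$, such that over $9Q$:
\begin{itemize}
\item[(C1)] $|\gamma_i|+|\nabla\gamma_i|\le\frac12$,
$w_i\le\delta^{1/(2\mu)}$, and each gap $G=\gamma_{i+1}-\gamma_i$ satisfies
$\sup G\le\frac{11}{10}\inf G$ and $G\ge10\max(\rho_i,\rho_{i+1})$;
\item[(C2)] $F(u)\cap\Omega(9Q)\subset\bigcup_iT_i(1)$;
\item[(C3)] $|u_i(y,\zeta)-p_i(\zeta)|\le L^{-2}+\eta_0|\zeta|^{\mu_i}$ for
$|\zeta|\le1/\theta$.
\end{itemize}
Its \emph{complexity} is the integer $\mm=\sum(2m_i-1)\le2m$.

Until the end of Section 6 we fix a nonempty configuration over a cube $Q_0$
of side $\ell_0\ge\delta^\nu$. The letter $Q$ denotes a dyadic subcube of $Q_0$
of side $\ell\ge\delta^{2\nu}$. Then
\begin{equation}\label{eq:w}
c\delta\le w_i\le\delta^{1/(3\mu)}\ell,
\end{equation}
where the lower bound follows from (C3), because $u$ is Lipschitz. We take
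$\kappa$ so small that $\theta^{N_2+2}\ge\delta^\nu$. Since the degrees are
bounded, $|\partial^\alpha\nabla\gamma_i|+|\partial^\alpha g_i|\le
C_\alpha\ell_0^{-|\alpha|}$, and
$|\partial^\alpha G|\le C\ell_0^{-|\alpha|}G$ for each gap.

Let $\lambda_i=(\eta_0L^2)^{-1/\mu_i}$. Apply \eqref{eq:opt} at scale
$w_i(\lambda_i+|\zeta|)$ and interpolate with (C3). If $\eta_0$ is small we
get, for $y\in8Q_0$ and $|\zeta|\le1/(2\theta)$,
\begin{gather}
|\nabla u|\le C\delta w_i^{-1}(\lambda_i+|\zeta|)^{\mu_i-1},\label{eq:grad}\\
|\nabla_\zeta(u_i-p_i)|\le\tfrac1{10}|\zeta|^{\mu_i-1}
\qquad\text{if }|\zeta|\ge\lambda_i.\label{eq:nondeg}
\end{gather}
Hence, over $8Q_0$, the free boundary lies in the tubes $T_i(\lambda_i)$.

The sheets cut $\Pi\cap\Omega(8Q_0)$ into strips. On each strip, outside these
tubes, either $u>0$ or $u\equiv0$. Let $\Lambda^*$ be the union of the closed
strips of the second kind. It coincides with $\Lambda(u)$ outside the tubes
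$T_i(\lambda_i)$. Within $T_i(1/\theta)$ it is empty if $\mu_i$ is even, it is
the real $\zeta$-axis if $\mu_i$ is odd, and it is the half axis $\zeta\le0$
otherwise.

Let $U_Q$ be the bounded harmonic function in $\Omega(3Q)\setminus\Lambda^*$
which vanishes on $\Lambda^*$ and equals $u$ on the rest of
$\partial\Omega(3Q)$. The data are continuous outside a polar set, which does
not affect the maximum principle. Put $v_Q=u-U_Q$.

\begin{lem}\label{lem:comp}
We have $0\le v_Q\le C\delta/L$. If the $i$-th sheet is not even, then
\begin{equation}\label{eq:neck}
v_Q\le C\delta\big(|\zeta|^{-1/4}+(\theta|\zeta|)^{1/4}\big)
\qquad\text{for }1\le|\zeta|\le1/(2\theta).
\end{equation}
\end{lem}

\begin{proof}
The function $v_Q$ is superharmonic outside $\Lambda^*$ and vanishes on
$\partial\Omega(3Q)$. On $\Lambda^*$ it equals $u\in[0,C\delta L^{-2}]$. So
$v_Q\ge0$. Outside $\Lambda^*$ the measure $-\Delta v_Q$ is carried by the
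strips $\Pi\cap T_i(\lambda_i)$. These have width $C\lambda_iw_i$, and by
\eqref{eq:grad} the density there is at most
$C\delta L^{-2}/(\lambda_iw_i)$. The Newtonian kernel $|x|^{-d}$, integrated
along a $d$-dimensional Lipschitz graph, gives the logarithm of the distance.
By \eqref{eq:w} the potential of this measure is therefore at most
$C\delta/L$. This proves the upper bound.

For \eqref{eq:neck} use the barrier
$$B=\big(|\zeta|^{-1/4}+(\theta|\zeta|)^{1/4}\big)\cos(\tfrac13\arg\zeta),
\qquad|\arg\zeta|<\pi .$$
We have
$w_i^2\Delta_xB=\big(\frac1{16}-\frac19+O(\rho_i/\ell)\big)|\zeta|^{-2}B<0$.
In the region considered $v_Q$ is subharmonic and at most $\delta$. It vanishes
on the negative axis and for $y\in\partial(3Q)$. So $v_Q\le C\delta B$.
\end{proof}

For a function $V$ on $\Omega(3Q)$ set
$$[V]_Q=\sup_{z_0}\ \ell^{-n}\int_{\Omega(3Q)\cap\{|z-z_0|<\ell\}}|V| .$$
The next estimate is uniform in the distances between the sheets.

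\begin{lem}\label{lem:tang}
Let $V$ be continuous inside $\Omega(3Q)$, zero on $\Lambda^*$ and harmonic
elsewhere. Let $W(y,z)=V(y,\gamma_i(y)+z)$. For $y\in\frac52Q$,
$w_i\le r\le\rho_i$ and every $\alpha$,
$$\Big(r^{-2}\int_{|z|<r}|\partial_y^\alpha W(y,z)|^2\,dz\Big)^{1/2}
\le C_\alpha L^{1/2}\ell^{-|\alpha|}[V]_Q .$$
\end{lem}

\begin{proof}
Let $t_i=\gamma_i(y_{Q_0})$. Put $\psi(y,t)=t+\gamma_i(y)-t_i$ on the thirds of
the intervals $[t_{i-1},t_i]$ and $[t_i,t_{i+1}]$ adjacent to $t_i$. For the
first and the last sheet use the same formula on the adjacent half line. On
the middle thirds interpolate linearly in $t$. By (C1),
\begin{equation}\label{eq:psi}
\tfrac12\le\psi_t\le2,\qquad
|\partial_y^\alpha\nabla_{y,t}\psi|\le C\ell_0^{-|\alpha|}.
\end{equation}
So $\widetilde V(y,t,x_n)=V(y,\psi(y,t),x_n)$ vanishes on a set independent of
$y$. Outside this set it solves a uniformly elliptic equation
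$\div(A\nabla\widetilde V)=0$, with
$|\partial_y^\alpha A|\le C_\alpha\ell^{-|\alpha|}$.

Since $|V|$ is subharmonic, it is bounded by $C[V]_Q$ over $\frac{11}4Q$.
Caccioppoli's inequality for difference quotients in $y$ bounds every
$\partial_y^\alpha\widetilde V$ in $H^1$ on smaller boxes of size comparable to
$\ell$. By Sobolev's inequality in $y$, for each $y\in\frac52Q$ the function
$f=\partial_y^\alpha\widetilde V(y,\cdot)$ satisfies
$$\int\big(|\nabla f|^2+\ell^{-2}f^2\big)\le C_\alpha\ell^{-2|\alpha|}[V]_Q^2$$
on the disc of radius $\ell/10$ about $t_i$. In two dimensions, the mean of
$f^2$ on a concentric disc of radius $r$ is at most $C\log(\ell/r)$ times the
left side. On the disc of radius $\rho_i$, $\widetilde V$ is a translate of $W$.
\end{proof}

Take $V=U_Q$. Then $[V]_Q\le C$, while $|W|\le C\delta\theta^{-\mu}$ for
$|z|\le\rho_i$. Interpolation in $y$, with derivatives of sufficiently high
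order, gives
\begin{equation}\label{eq:Uy}
\Big(\rho_i^{-2}\int_{|z|<\rho_i}|\nabla_yW|^2\,dz\Big)^{1/2}
\le\delta\theta^{-\mu-1}/\ell,\qquad y\in\tfrac52Q .
\end{equation}

\section{Two-dimensional profiles}

We first show that the cross sections of $u$ vary on the scale $\ell_0$, up to
a power of $\theta$, however small the widths are.

\begin{lem}\label{lem:lip}
For $y\in2Q_0$ and $|\zeta|\le1/(6\theta)$ we have
$|\nabla_yu_i|\le\theta^{-\mu-3}/\ell_0$.
\end{lem}

\begin{proof}
Let $U=U_{Q_0}$ and $H=\delta\theta^{-\mu-1}/\ell_0$. We work in a ball $B$ of
radius $\ell_0/10$ about the point in question. Let $\chi$ be a smooth cut-off
which, near each sheet, is a fixed function of $|z-\gamma_j(y)|/\rho_j$. It
vanishes where this ratio is at most $\frac14$, and equals one where all these
ratios are at least $\frac13$. The function $V=u-\chi U$ vanishes on
$\Lambda(u)$, and outside $\Lambda(u)$
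$$\Delta V=f:=-2\nabla\chi\cdot\nabla U-U\Delta\chi .$$
Away from the sheets, $U$ and $u-U$ are locally harmonic, possibly after odd
reflection. With \eqref{eq:grad} and Lemma~\ref{lem:comp} this gives
\begin{equation}\label{eq:gradV}
|\nabla V|\le C\delta\theta^{-\mu}
\Big(\frac1{\ell_0}+\sum_j\frac1{\rho_j+|z-\gamma_j(y)|}\Big).
\end{equation}

Write $\partial=\partial_{x_{n-1}}$ and let $X=\partial_{y_1}+\xi\partial$,
where $\xi(y,\psi(y,t))=\partial_{y_1}\psi(y,t)$. By \eqref{eq:psi},
$|\xi|\le C$ and $|\nabla\xi|\le C/\ell_0$. Where $|z-\gamma_j|\le\rho_j$ we
have $\xi=\partial_{y_1}\gamma_j$. Hence $X\chi=0$. In $B\setminus\Lambda(u)$,
in the sense of distributions,
$$\Delta(XV)=\div Z+Xf+f\partial\xi,\qquad
Z=\partial V\,\nabla\xi+(\nabla\xi\cdot\nabla V)e_{n-1}-\partial\xi\,\nabla V .$$

We claim that $|Xf+f\partial\xi|\le CH\rho_j^{-2}$ on the part of the support
of $f$ around the $j$-th sheet. At a point $x$ of this set let $e=X(x)$, a
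constant vector. In $B_{c\rho_j}(x)$ we have $|X-e|\le C\rho_j/\ell_0$, so by
\eqref{eq:Uy} the mean square of $\partial_eU$ there is at most $CH^2$. This
function is harmonic after reflection. Thus
$|\partial_eU|+\rho_j|\nabla\partial_eU|\le CH$ at $x$. Moreover $X\chi=0$
gives $\rho_j|X\nabla\chi|+\rho_j^2|X\Delta\chi|\le C/\ell_0$. The claim
follows.

Let $\Phi$ be the Newtonian potential with
$\Delta\Phi=\div(Z1_B)+(Xf+f\partial\xi)1_B$. It is continuous. Integrate first
along the graphs parallel to each sheet, and use \eqref{eq:gradV} and
$$\int_{|z|<2}\frac{dz}{|z-z_0|(\rho_j+|z|)}\le CL .$$
This gives $|\Phi|\le CHL$. Now $XV$ is continuous and vanishes on
$\Lambda(u)$, so $(|XV-\Phi|-\sup|\Phi|)^+$ is subharmonic in $B$. By
\eqref{eq:gradV} the mean of $|XV|$ on $B$ is at most $CH$. So $|XV|\le CHL$ at
the center, near which $V=u$. Finally
$$\delta\,\partial_{y_1}u_i=Xu+w_i\,\partial_{y_1}g_i\,\Re\zeta\;\partial u,$$
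and the last term is $O(H)$ by \eqref{eq:grad}. The other variables $y_j$ are
treated in the same way.
\end{proof}

Let $J_i$ be $\{0,1,\dots\}$ if $\mu_i$ is even, $\{1,2,\dots\}$ if $\mu_i$ is
odd, and $\{\frac12,\frac32,\dots\}$ otherwise. For $j\in J_i$ and
$\Im\zeta\ge0$ let $h_j=-\Im\zeta^j$ if $\mu_i$ is odd and $h_j=\Re\zeta^j$
otherwise, extended evenly. These functions are orthogonal on circles, and
$h_{\mu_i}=p_i$. They are the separated solutions of the \emph{planar linear
problem}: to be even, zero on the cross section of $\Lambda^*$, and harmonic
elsewhere. Put $R_0=1/(8\theta)$.

\begin{lem}\label{lem:slice}
In the disc $|\zeta|<R_0$ the following holds.

{\rm(a)} If $y_0\in\frac32Q_0$, there is a solution $\bar u_i$ of the planar
thin obstacle problem with $|u_i(y_0,\cdot)-\bar u_i|\le\theta^{N_2}$.

{\rm(b)} If $y_0\in2Q$, there is a solution $\bar U_i$ of the planar linear
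problem with $|(U_Q)_i(y_0,\cdot)-\bar U_i|\le\theta$.
\end{lem}

\begin{proof}
Define a coordinate $\zeta^0$ like $\zeta$, with $\gamma_i$ replaced by its
tangent plane at $y_0$. Then $w_i\zeta^0$ is an orthogonal projection, so
planar solutions composed with $\zeta^0$ are solutions in $n$ variables. On the
cylinder $\{|y-y_0|<w_i\theta^{-2},\ |\zeta^0|<R_0\}$ we have
$|\zeta-\zeta^0|\le C\theta^{-4}w_i/\ell$.

(a) Let $\bar u_i$ have the boundary values of $u_i(y_0,\cdot)$. By
Lemma~\ref{lem:lip} and \eqref{eq:grad}, the subharmonic function
$|u/\delta-\bar u_i(\zeta^0)|$ is at most $\theta^{-N}w_i/\ell_0$ on the
lateral boundary of the cylinder. It is at most $C\theta^{-\mu}$ at the ends,
whose harmonic measure at $y=y_0$ is $O(e^{-c/\theta})$. For $\kappa$ small we
conclude by \eqref{eq:w}.

(b) At scale $\rho_i$ the set $\Lambda^*$ is empty, a hyperplane, or a smooth
half hyperplane. So $\theta^\mu U_Q/\delta$ satisfies a uniform H\"older
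estimate at that scale. Together with \eqref{eq:Uy} this gives
$$|U_Q/\delta-(U_Q)_i(y_0,\zeta^0)|\le e:=\theta^{-N}(w_i/\ell)^{\alpha}$$
in the cylinder, for some $\alpha=\alpha(n)>0$. Let $\bar U_i$ have the
boundary values of $(U_Q)_i(y_0,\cdot)$. The sets on which $U_Q$ and
$\bar U_i(\zeta^0)$ are required to vanish differ only where
$|\zeta|\le C\theta^{-4}w_i/\ell$. There both $|U_Q/\delta|$ and $|\bar U_i|$
are at most $e$, after adjusting $N$ and $\alpha$. Hence
$(|U_Q/\delta-\bar U_i(\zeta^0)|-2e)^+$ is subharmonic, and we conclude as
in (a).
\end{proof}

Let $\chi_j$ be $h_j$ times a smooth radial function supported in
$1<|\zeta|<2$, with $\int\chi_jh_j=1$. For $j\in J_i$, $j\le\mu_i$, define
$$a_{ij}(y)=\int(U_Q)_i(y,\zeta)\,\chi_j(\zeta)\,d\zeta .$$
Expand $\bar U_i$ in the $h_j$ and use $|\bar U_i|\le C\theta^{-\mu_i}$. We
obtain, for $y\in2Q$ and $|\zeta|\le R_0/2$,
\begin{equation}\label{eq:exp}
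\Big|(U_Q)_i(y,\zeta)-\sum_{j\le\mu_i}a_{ij}(y)h_j(\zeta)\Big|
\le C\theta(1+|\zeta|)^{\mu_i+1}.
\end{equation}
Define the amplitude, the shift and the \emph{defect} by
$$A_i=a_{i\mu_i},\qquad\beta_i=\frac{a_{i,\mu_i-1}}{\mu_iA_i},\qquad
b_{ij}=a_{ij}-\binom{\mu_i}{\mu_i-j}A_i\beta_i^{\mu_i-j}.$$
By (C3) and Lemma~\ref{lem:comp} we have $\frac12\le A_i\le2$ and
$|\beta_i|\le\frac12$ if $\eta_0$ is small. By the binomial formula,
\begin{equation}\label{eq:binom}
\sum_{j\le\mu_i}a_{ij}h_j(\zeta)=A_ip_i(\zeta+\beta_i)
+\sum_{j\le\mu_i}b_{ij}h_j(\zeta)
\end{equation}
when $\mu_i$ is an integer. Otherwise \eqref{eq:binom} holds for $|\zeta|\ge1$
with an error $O(|\zeta|^{-1/2})$. We denote by $a_Q$ and $b_Q$ the vectors of
all the $a_{ij}$ and $b_{ij}$, with the maximum norm.

\section{Decay of the defect}

From now on $Q$ is obtained from $Q_0$ by repeated division into $M^d$ equal
\emph{children}. Let
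$$\|f\|_Q=\max_{|\alpha|\le K}\ \ell^{|\alpha|}\sup_{2Q}|\partial^\alpha f|,$$
and let $\|f\|'_Q$ be the same maximum over $1\le|\alpha|\le K$. Set
$$S_Q=L^{3/4}\,[v_Q]_Q/\delta,\qquad E_Q=\|b_Q\|_Q+S_Q+\theta^{\sigma_0}.$$
By Lemma~\ref{lem:comp}, $S_Q\le CL^{-1/4}$. Let $T^*$ be the union of the
tubes $T_i(\theta^{-1/2})$ over the sheets that are not even. By
\eqref{eq:neck},
\begin{equation}\label{eq:Tstar}
v_Q\le C\delta\theta^{1/8}\qquad\text{on }\partial T^* .
\end{equation}

\begin{lem}\label{lem:step}
Let $\ell\le\theta^\ep\ell_0$ and let $Q'$ be a child of $Q$. Then
$\|a_Q\|_Q+E_Q\le C$, and
\begin{gather}
v_Q\le C\delta E_Q\qquad\text{in }\Omega(\tfrac32Q)\setminus T^*,
\label{eq:vE}\\
\|b_{Q'}-b_Q\|_{Q'}+S_{Q'}\le\omega E_Q,\qquad\omega=CL^{-1/4}.\label{eq:rec}
\end{gather}
\end{lem}

\begin{proof}
For any $Q$ and any child $Q'$, the maximum principle gives
$U_Q\le U_{Q'}\le u$ in $\Omega(3Q')$. The coefficient $a_{ij}$ is an average
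of $U_Q(y,\gamma_i(y)+z)/\delta$ over $|z|<3w_i$, against a kernel that is
smooth in $y$ at scale $\ell_0$. So Lemma~\ref{lem:tang}, applied to
$U_{Q'}-U_Q$, gives
\begin{equation}\label{eq:aa}
\|a_{Q'}-a_Q\|_{Q'}\le CL^{-1/4}S_Q .
\end{equation}
In particular $\|a_{Q'}\|'_{Q'}\le M^{-1}\|a_Q\|'_Q+CL^{-1/2}$. We always have
$|a_Q|\le C$. Interpolating this with Lemma~\ref{lem:tang} for $U_{Q_0}$, with
$|\alpha|$ large, we get $\|a_{Q_0}\|_{Q_0}\le\theta^{-\ep}$. Hence
$\|a_Q\|_Q\le C$ once $\ell\le\theta^\ep\ell_0$. As $b$ is a smooth function of
$a$, it follows that $E_Q\le C$ and that \eqref{eq:aa} holds for $b$ as well.

At a point of $\Lambda(u)$ in the tube $T_i(1)$ of an even sheet, over $2Q$,
we have $v_Q=-U_Q\le C\delta(|b_Q|+\theta)$ by \eqref{eq:exp} and
\eqref{eq:binom}. At the other points of $\Lambda(u)\cup\Lambda^*$ outside
$T^*$ we have $v_Q=0$. In view of \eqref{eq:Tstar}, the function
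$(v_Q-C\delta E_Q)^+$, extended by zero to $T^*$ and to $|z|\ge1$, is
subharmonic over $2Q$. The mean value inequality gives \eqref{eq:vE}.

Finally, let
$$\Phi(x)=\sum_i\int_{4Q'}|x-(y',\gamma_i(y'))|^{-d}\,dy' .$$
This function is harmonic off the sheets and $[\Phi]_{Q'}\le C$. By
\eqref{eq:w}, $\Phi\ge cL$ on every tube $T_i(\theta^{-1/2})$ over $3Q'$.
Outside these tubes $v_{Q'}$ is subharmonic. It vanishes on
$\partial\Omega(3Q')$, and $v_{Q'}\le v_Q\le C\delta E_Q$ on the boundaries of
the tubes. So $v_{Q'}\le C\delta E_Q\Phi/L$ outside the tubes. The tubes
contribute at most $\delta\theta$ to $[v_{Q'}]_{Q'}$. Thus
$S_{Q'}\le CL^{-1/4}E_Q$.
\end{proof}

Put $\bar b_Q=|b_Q(y_Q)|$ and $e_Q=\|b_Q\|'_Q+S_Q$. We call a cube with
$\ell\le\theta^\ep\ell_0$ \emph{frozen} if
$$\bar b_Q\ge\theta^{\sigma_0/2}\qquad\text{and}\qquad e_Q\le\bar b_Q/(10d).$$

\begin{lem}\label{lem:frozen}
Every descendant $Q$ of a frozen cube, of side at least $\delta^{2\nu}$, has
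$\bar b_Q\ge\theta^{2\sigma_0/3}$.
\end{lem}

\begin{proof}
Let $q=e_Q/\bar b_Q$. As long as $q\le1/(10d)$ and
$\bar b_Q\ge\theta^{\sigma_0}$, we have $E_Q\le3\bar b_Q$. Then \eqref{eq:rec}
gives, for a child,
$$\bar b_{Q'}\ge(1-dq-3\omega)\bar b_Q,\qquad q'\le2q/M+6\omega .$$
So the bound on $q$ persists, and in $j$ steps $\bar b$ is multiplied by at
least $c(1-C\omega)^j$. Since $j\le CL$, this factor is at least
$ce^{-CL^{3/4}}\ge\theta^{\sigma_0/6}$. In particular the lower bound on
$\bar b$ persists too.
\end{proof}

Let $\ell_*$ be the largest number $M^{-j}\ell_0$ not exceeding
$\theta^{N_2}\ell_0$.

\begin{lem}\label{lem:part}
The cube $Q_0$ can be divided into three families of cubes such that:
\begin{itemize}
\item[(i)] if $Q\in\QQ_1$, then $\ell_*\le\ell\le\theta^\ep\ell_0$ and
$E_Q\le\theta^{\sigma_0/4}$;
\item[(ii)] if $Q\in\QQ_2$, then $\ell=\ell_*$;
\item[(iii)] if $Q\in\QQ_3$, then $\ell=\ell_*$ and
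$\bar b_Q\ge\theta^{2\sigma_0/3}$;
\item[(iv)] $\sum_{\QQ_1\cup\QQ_2}\ell(Q)^{s_0}\le\theta^{-2\ep}\ell_0^{s_0}$.
\end{itemize}
\end{lem}

\begin{proof}
We begin with a remark on a polynomial $P$ of degree less than $K$. Divide the
unit cube into cubes $Q'$ of side $h$. Then all but $Ch^{1-d}$ of them satisfy
\begin{equation}\label{eq:poly}
\|P\|'_{Q'}\le|P(y_{Q'})|/(40d),
\end{equation}
with $C=C(d,K)$. Indeed, if \eqref{eq:poly} fails, the equivalence of norms on
polynomials shows that $h|\nabla P|>c|P|$ on a fixed fraction of $Q'$. On a
line parallel to a coordinate axis, $P'/P$ is a sum of fewer than $K$ terms
$1/(t-t_l)$. So the set $\{h|\nabla P|>c|P|\}$ has measure at most $Ch$ in the
unit cube, and the remark follows. It extends to vectors of polynomials, by
applying it to each component.

Now let $\ell\le\theta^\ep\ell_0$ and $E_Q>\theta^{\sigma_0/4}$. We claim that
\begin{equation}\label{eq:count}
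\sum_{Q'}\ell(Q')^{s_0}E_{Q'}^\ep\le\ell^{s_0}E_Q^\ep,
\end{equation}
where the sum runs over the children that are not frozen. In this paragraph
constants do not depend on $M$. Take $M=M_1^{1/\ep}$ with $M_1$ a power of two,
and divide $Q$ first into $M_1^d$ cubes. On each of these let $P$ be the Taylor
polynomial of $b_Q$ of degree $K-1$. By \eqref{eq:rec}, for $\delta$ small, the
children $Q'$ inside this cube satisfy $E_{Q'}\le2E_Q$ and
$$\|b_{Q'}-P\|_{Q'}+S_{Q'}+\theta^{\sigma_0/2}\le t:=CM_1^{-K}E_Q .$$
In all, at most $CM_1^d(M/M_1)^{d-1}=CM^{d-1+\ep}$ children violate
\eqref{eq:poly}. A child satisfying \eqref{eq:poly} is frozen if
$|P(y_{Q'})|\ge40dt$, and otherwise it has $E_{Q'}\le Ct$. Since
$M_1^{\ep K}=M^d$, we get
$$\sum_{Q'}E_{Q'}^\ep\le C(M^{d-1+\ep}+1)E_Q^\ep .$$
This gives \eqref{eq:count} if $\ep<s_0-d+1$ and $M$ is large.

Start from the first generation with side at most $\theta^\ep\ell_0$. Over it,
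the sum of $\ell(Q)^{s_0}E_Q^\ep$ is at most $C\theta^{-\ep}\ell_0^{s_0}$.
Subdivide a cube unless it is frozen, or has $E_Q\le\theta^{\sigma_0/4}$, or
has side $\ell_*$. Divide the frozen cubes so obtained into cubes of side
$\ell_*$. These form $\QQ_3$, and (iii) is Lemma~\ref{lem:frozen}. The
remaining cubes go to $\QQ_1$ if $E_Q\le\theta^{\sigma_0/4}$, and to $\QQ_2$
otherwise. Then (iv) follows from \eqref{eq:count} and
$E_Q\ge\theta^{\sigma_0}$.
\end{proof}

\section{Refinement of a configuration}

In this section we assume $|\gamma_i|+|\nabla\gamma_i|\le\frac14$ on $9Q_0$. A
configuration over $Q'\subset Q_0$, of accuracy $\delta'=\tau\delta$, is a
\emph{refinement} of the given one if:
\begin{itemize}
\item[a)] $\theta^{N_1}\le\tau\le\theta^{\sigma_1}$;
\item[b)] each new sheet has a parent $i$, with $|\gamma'-\gamma_i|\le2w_i$ on
$9Q'$;
\item[c)] the numbers $m'$ of the sheets with parent $i$ add up to at most
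$m_i$.
\end{itemize}
Primes refer to the new configuration. Note that $\delta'\ge\delta^2$ and
$\theta'\ge\theta^2$. We have $\mm'\le\mm$, with equality only if each old
sheet is the parent of exactly one new sheet, of the same degree.

In both constructions below, $\ell(Q')=o(\ell_0)$,
$\ell(Q')\ge\delta^{2\nu}$ and $w'\le C\tau^{1/\mu}w_i$. It follows that
$w'\le(\delta')^{1/(2\mu)}$, that $\rho'=o(\rho_i)$, and that
$|\nabla(\gamma'-\gamma_i)|=o(1)$. Moreover a gap between sheets with different
parents is constant on $9Q'$ up to a factor $1+o(1)$. So (C1) needs to be
checked only for gaps between sheets with the same parent.

\begin{lem}\label{lem:center}
Divide $Q\in\QQ_1$ into equal dyadic cubes $Q'$, of side between
$\theta^\ep\ell/2$ and $\theta^\ep\ell$. Then there is a refinement over
each $Q'$.
\end{lem}

\begin{proof}
Let $y\in\frac32Q$ and $1\le|\zeta|\le R_0/2$. Use \eqref{eq:exp} and
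\eqref{eq:binom}, together with \eqref{eq:vE} for even sheets and
\eqref{eq:neck} for the others. We get
$$|u_i-A_ip_i(\zeta+\beta_i)|\le
C\big(\theta^{\sigma_0/4}|\zeta|^{\mu_i}+\theta|\zeta|^{\mu_i+1}
+|\zeta|^{-1/4}\big).$$
On the circle $|\zeta|=\theta^{-\sigma_0/(8\mu)}$ the right side is at most
$C\theta^{2\sigma_1}$. For fixed $y$, the function $A_ip_i(\zeta+\beta_i)$ is a
planar solution. By Lemma~\ref{lem:slice}(a) and the maximum principle the same
bound holds inside the circle. Hence, for all $|\zeta|\le R_0/2$,
\begin{equation}\label{eq:better}
|u_i-A_ip_i(\zeta+\beta_i)|\le C\theta^{2\sigma_1}
+C\big(\theta^{\sigma_0/4}+\theta|\zeta|\big)|\zeta+\beta_i|^{\mu_i}.
\end{equation}

Take $\tau=\theta^{\sigma_1}$ and $w_i'=w_i(\tau/A_i(y_{Q'}))^{1/\mu_i}$, and
keep the degrees and the signs. Let $\gamma_i'-\gamma_i$ be the Taylor
polynomial of $-w_ig_i\beta_i$ at $y_{Q'}$, of degree $K-1$. Since
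$\|a_Q\|_Q\le C$, the Taylor remainder on $10Q'$ is
$O(w_i\theta^{\ep K})=O(w_i\theta)$. Also $A_i/A_i(y_{Q'})$ and $g_i'/g_i$ are
$1+o(1)$ there. So
$$\zeta+\beta_i=\frac{w_i'}{w_i}\big(\zeta'+o(|\zeta'|)+O(\theta/\tau)\big),$$
and $\theta|\zeta|=o(1)$ when $|\zeta'|\le1/\theta'$. Dividing
\eqref{eq:better} by $\tau$ gives (C3), even over $10Q'$.

As in \eqref{eq:nondeg}, it follows that over $9Q'$ there is no free boundary
point with $1\le|\zeta'|\le1/(2\theta')$. The old tube $T_i(1)$ lies in
$\{|\zeta'|\le C/\tau\}$, so (C2) holds.
\end{proof}

\begin{lem}\label{lem:split}
There is a refinement over every $Q\in\QQ_2\cup\QQ_3$. If $Q\in\QQ_3$, it has
$\mm'<\mm$.
\end{lem}

\begin{proof}
Let $\bar u_i$ be given by Lemma~\ref{lem:slice}(a) at $y_Q$. By
Lemma~\ref{lem:lip},
\begin{equation}\label{eq:const}
|u_i(y,\zeta)-\bar u_i(\zeta)|\le\theta^{4mN_1}
\qquad\text{for }y\in9Q,\ |\zeta|<R_0 .
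\end{equation}
The function $q=(2\partial_\zeta\bar u_i)^2$ is holomorphic in the upper half
disc and real on the real axis, so it extends holomorphically to the disc. By
\eqref{eq:nondeg} and interpolation, its ratio to
$(2\partial_\zeta p_i)^2=\pm\mu_i^2\zeta^{m_i}$ differs from $1$ by at most
$\frac12$ for $1\le|\zeta|\le R_0/2$. By Rouch\'e's theorem and the maximum
principle,
\begin{equation}\label{eq:hopf}
q=G(\zeta)\prod_{l=1}^{m_i}(\zeta-\zeta_l),\qquad|\zeta_l|<1,
\end{equation}
where $c\le|G|\le C$ and $|G'|\le C\theta$ for $|\zeta|\le R_0/4$.

\medskip\noindent
\emph{Choice of $\tau$.} Put $t_l=\Re\zeta_l$ and
$$\varphi_l(r)=r\prod_j(r+|t_l-\zeta_j|)^{1/2}.$$
We have $1\le r\varphi_l'/\varphi_l\le\mu$. Over all sheets there are at most
$m^2+m$ numbers of the form $\varphi_l(|t_l-\zeta_j|)$ or $\bar u_i(t_l)$.
Choose $\tau=\theta^{20\mu j}$, with $1\le j\le m^2+m+1$, so that none of them
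lies in $(\tau\theta^{10\mu},\tau\theta^{-10\mu})$. Define $r_l$ by
$\varphi_l(r_l)=\tau$. Then $c\tau\le r_l\le\tau^{1/\mu}\le\theta^{20}$. Every
zero $\zeta_j$ is either \emph{near} $t_l$, at distance at most
$\theta^{10}r_l$, or at distance at least $\theta^{-10}r_l$.

Call $l$ \emph{active} if $\zeta_l$ is near $t_l$ and $\bar u_i(t_l)\le\tau$;
then in fact $\bar u_i(t_l)\le\tau\theta^{10\mu}$. Let $l,j$ be active, with
$r_j\le r_l$. If $\zeta_j$ is near $t_l$, then $r_j$ and $r_l$ are comparable,
and $t_j,t_l$ have the same near zeros. Otherwise
$|t_l-t_j|\ge\frac12\theta^{-10}r_l$, and they have no near zero in common. We
keep one active index for each set of near zeros.

\medskip\noindent
\emph{The new sheets.} Let $l$ be such an index, with $m'$ near zeros, and let
$\mu'=1+m'/2$. For $\theta^5r_l\le|\zeta-t_l|\le\theta^{-5}r_l$, formula
\eqref{eq:hopf} shows that $q$ is a real multiple of
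$(\zeta-t_l)^{m'}(1+O(\theta^5))$. Integrate $\sqrt q$, using the maximum
principle for $q$ in the inner disc. In the upper half of the disc
$|\zeta-t_l|\le\theta^{-5}r_l$ we find
\begin{equation}\label{eq:cone}
\big|\bar u_i-\Re\big(B(\zeta-t_l)^{\mu'}\big)\big|
\le C\theta^5\big(\tau+|B||\zeta-t_l|^{\mu'}\big),
\end{equation}
where $B^2$ is real and $c\tau\le|B|r_l^{\mu'}\le C\tau$. There are finitely
many possibilities for $\Re(B\zeta^{\mu'})/|B|$, and a uniform limit of
solutions is a solution. So for small $\delta$ this function is
$p_{\mu'}(\zeta)$ or $p_{\mu'}(-\bar\zeta)$, and $\mu'\in\MM$.

Define a sheet of degree $\mu'$, with the corresponding sign, by
$$\gamma'=\gamma_i+w_ig_i(y_Q)t_l,\qquad w'=w_i(\tau/|B|)^{1/\mu'}.$$
Its width is comparable to $w_ir_l$. Gaps between sheets with the same parent
are constant, and at least $c\theta^{-10}$ times the widths. This gives (C1).
Since $g_i/g_i(y_Q)=1+O(\theta^{N_2})$ on $9Q$, (C3) follows from
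\eqref{eq:const} and \eqref{eq:cone}.

To prove (C2), take a free boundary point over $9Q$. It lies in some $T_i(1)$,
at $\zeta=t$ say, and $u$ and $\nabla u$ vanish there. By \eqref{eq:const} and
interpolation, $\bar u_i(t)\le\theta^{4mN_1}$ and
$|q(t)|\le C\theta^{8mN_1/3}$. By \eqref{eq:hopf},
$|t-\zeta_l|\le\theta^{2N_1}$ for some $l$. This is $o(\tau)$, so $l$ is
active. The point therefore lies in the new tube $\{|\zeta'|<1\}$ of the index
that was kept for $l$.

\medskip\noindent
\emph{The complexity drops.} Suppose that $\mm'=\mm$. We show that
$\bar b_Q\le C\theta^{\sigma_0}$, so that $Q\notin\QQ_3$. For each $i$, all
the zeros in \eqref{eq:hopf} are now near a single active point $t$. Integrate
$\sqrt q$ as before, and use (C3) to identify the profile. We get
\begin{equation}\label{eq:nosplit}
|u_i(y,\zeta)-Ap_i(\zeta-t)|\le C\theta(1+|\zeta|)^{\mu_i+1},
\qquad y\in9Q,\ |\zeta|\le R_0/4,
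\end{equation}
with a constant $A\in[c,C]$. It suffices to show that, for all $j\le\mu_i$,
\begin{equation}\label{eq:coef}
\Big|a_{ij}(y_Q)-\binom{\mu_i}{\mu_i-j}A(-t)^{\mu_i-j}\Big|
\le C\theta^{\sigma_0}.
\end{equation}

If the sheet is not even, take $R=\theta^{-1/(\mu+1)}$. By \eqref{eq:exp},
\eqref{eq:nosplit} and $v_Q\le\delta$, the function
$\sum a_{ij}h_j-Ap_i(\zeta-t)$ is bounded by $C$ on $|\zeta|=R$. Projecting on
$h_j$ bounds the left side of \eqref{eq:coef} by
$CR^{-j}\le CR^{-1/2}\le C\theta^{\sigma_0}$.

If the sheet is even, $p_i$ has zero normal derivative on the real axis. So
\eqref{eq:nosplit} and interpolation give
$|u_{x_n}|\le C\delta\theta^{1/3}/w_i$ on $\Pi\cap T_i(1)$. The part of
$-\Delta u$ in the even tubes thus has potential at most $C\delta\theta^{1/3}L$.
With \eqref{eq:Tstar}, the maximum principle gives
$v_Q\le C\delta\theta^{1/8}$ outside $T^*$. Now \eqref{eq:coef} follows by
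projecting on the circle $|\zeta|=2$.
\end{proof}

\section{The free boundary near a two-dimensional profile}

Iterating the refinement, we obtain the local result.

\begin{thm}\label{thm:sheets}
Let $n\ge3$, $\mu\in\MM$, $k\ge2$, $s>n-3$ and $\eta>0$. There is
$\bar\ep=\bar\ep(n,\mu,k,s,\eta)>0$ with the following property. Let $u$ be a
solution in $B_1$ with $|u-p_\mu(z)|\le\bar\ep$. Then there are functions
$f_1,\dots,f_{2\mu-2}$ with $\|f_j\|_{C^k(\real^{n-2})}\le\eta$, and countably
many balls $B_{r_l}(x_l)$ with $\sum r_l^s\le\eta$, such that
$$F(u)\cap B_{1/2}\subset\bigcup_j\{x_{n-1}=f_j(y),\ x_n=0\}\ \cup\
\bigcup_lB_{r_l}(x_l).$$
\end{thm}

\begin{proof}
We may assume $s<d$ and $\eta<1$. After rescaling, suppose that
$|u-p_\mu|\le\delta_1/\log^2\delta_1$ in $B_4$, with $\delta_1$ small. We must
cover $F(u)\cap B_2$. As in \eqref{eq:nondeg}, $F(u)\cap B_3$ lies in
$\{|z|<\delta_1^{1/\mu}\}$. Cover $\{|y|\le2\}$ by dyadic cubes of a small
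fixed side. Over each of them the single sheet $\gamma=0$, of degree $\mu$ and
width $\delta_1^{1/\mu}$, is a configuration of accuracy $\delta_1$.

Call a configuration over $Q$, of accuracy $\delta$, \emph{alive} if it is
nonempty and $\ell(Q)\ge\delta^\nu$. Replace each alive configuration by the
refinements given by Lemmas~\ref{lem:part}--\ref{lem:split}, whose cubes divide
$Q$, and repeat. In generation $j$ the accuracies are at most
$\delta_1^{(1+\kappa\sigma_1)^j}$. In each step the sheets move by at most
$C\delta^{1/(3\mu)}$ in $C^1$. So the assumption
$|\gamma_i|+|\nabla\gamma_i|\le\frac14$ holds throughout.

\medskip\noindent
\emph{Counting.} Let $\ep_0=\nu(s-s_0)$. We require
$\ep<\sigma_1\ep_0/8$ and $2m(N_2+1)\kappa\le\ep_0/2$. Give a configuration
the weight
$$\WW=\ell(Q)^{s_0}\,\delta^{\,\ep_0-(N_2+1)\kappa\mm}.$$
The exponent of $\delta$ lies in $[\ep_0/2,\ep_0]$. Since $s_0>d-1$, dividing a
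cube into cubes $h$ times as large multiplies the sum of the $\ell^{s_0}$ by at
most $1/h$. By Lemma~\ref{lem:part}(iv), the refinements that come from
$\QQ_1\cup\QQ_2$ have total weight at most
$C\theta^{-3\ep}\theta^{\sigma_1\ep_0/2}\WW\le\WW/4$. Those from $\QQ_3$ have
smaller complexity, so their total weight is at most
$C\theta^{-N_2}\theta^{N_2+1}\WW\le\WW/4$. The weights of all generations
therefore add up to at most $C\delta_1^{\ep_0/2}$.

\medskip\noindent
\emph{The balls.} Consider a refinement over $Q'$, of side $\ell'$, accuracy
$\delta'$ and weight $\WW'$. If it is empty, there is no free boundary over
$Q'$. If $\ell'<(\delta')^\nu$, the free boundary over $Q'$ lies in $m$ balls of
radius $C\ell'$, and $(\ell')^s\le(\ell')^{s_0}(\delta')^{\ep_0}\le\WW'$.

If it is alive, consider the layer of $Q'$ within distance
$t=\ell'(\delta')^\nu$ of $\partial Q'$. The widths are at most $t$. So the
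free boundary over this layer lies in $C(\ell'/t)^{d-1}$ balls of radius $Ct$,
and $(\ell'/t)^{d-1}t^s\le\WW'$. All these balls together have
$\sum r_l^s\le C\delta_1^{\ep_0/2}$.

\medskip\noindent
\emph{The graphs.} Give the labels $1,\dots,m$ to each initial sheet. At each
refinement give every new sheet $m'$ of the labels of its parent, with
different sheets receiving disjoint sets. For an alive refinement let
$\chi_{Q'}$ be a cut-off supported in the interior of $Q'$, equal to one off
the layer, with $|D^j\chi_{Q'}|\le Ct^{-j}$ for $j\le k$. Put
$$f_j=\sum\chi_{Q'}\,(\gamma'-\gamma).$$
The sum runs over the alive refinements that have a sheet $\gamma'$ with label
$j$, and $\gamma$ is its parent. If the parent has accuracy $\delta$, then
$t\ge(\delta')^{2\nu}\ge\delta^{4\nu}$. So the $C^k$ norm of the term is at
most $C\delta^{1/(2\mu)-4\nu k}\le\delta^{1/(4\mu)}$. Terms of the same
generation have disjoint supports. Hence $\|f_j\|_{C^k}\to0$ as $\delta_1\to0$.

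Let $x=(y,z)\in F(u)\cap B_2$ lie in none of the balls. In every generation
$y$ belongs to the cube of an alive refinement, and $\chi_{Q'}(y)=1$. By (C2),
$x$ lies in the tube $\{|\zeta|<1\}$ of one sheet of each generation. By the
separation in (C1), each of these sheets is the parent of the next. So they
have a label $j$ in common. The series $f_j(y)$ telescopes and the widths tend
to zero. Thus $x_{n-1}=f_j(y)$.
\end{proof}

\section{Covering of the free boundary and curvature estimates}

A \emph{$C^k$ disc of radius $r$} is a subset of $\Pi$ which, after a rigid
motion of $\Pi$, has the form
$$\{x_{n-1}=rf(y/r),\ |y|<r\},\qquad\|f\|_{C^k(\{|y|<1\})}\le1 .$$
Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $n\ge3$, $k\ge2$ and $s>n-3$. Let $u\not\equiv0$ be a solution in $B_1$
with $D(0,1)\le D_0$. Then there are countably many $C^k$ discs $\Sigma_j$, of
radii $r_j\le1$, such that
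$$\HH^s\Big(F(u)\cap B_{1/2}\setminus\bigcup_j\Sigma_j\Big)=0,\qquad
\sum_jr_j^s\le C(n,k,s,D_0).$$
\end{thm}

\begin{proof}
Solutions in a ball, with bounded frequency and unit $L^2$ norm on the
boundary, are compact in $C^1_{\rm loc}$ on each side of $\Pi$. Their limits
are nonzero, and by analyticity they vanish on no open set. In particular
$D(x,r)\le D_1(n,D_0)$ for $x\in\Pi\cap B_{3/4}$ and $r\le\frac18$.

Let $\BB(\lambda)$ be the family of balls $B_r(x)$ with $x\in F(u)$,
$r\le\frac1{80}$, $B_{2r}(x)\subset B_{3/4}$, and $D(x',r)\le\lambda$ for all
$x'\in F(u)\cap B_{2r}(x)$. It is empty if $\lambda<\frac32$. If
$B_r(x)\in\BB(\lambda)$, so is every ball of radius at most $r/2$ centered on
$F(u)\cap B_r(x)$.

We claim that there are $\ep_1>0$ and $C_1\ge1$, depending only on
$n,k,s,D_0$, with the following property. For $\lambda\le D_1$ and
$B_r(x)\in\BB(\lambda)$, the set $F(u)\cap B_r(x)$ is covered by
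\begin{itemize}
\item[(i)] at most $2D_1$ $C^k$ discs of radius $2r$;
\item[(ii)] balls in $\BB(\lambda)$ with $\sum r_l^s\le r^s/2$;
\item[(iii)] at most $C_1$ balls of radius $\ep_1r$ in $\BB(\lambda-\ep_1)$.
\end{itemize}

Rescale so that $x=0$ and $r=1$, and let
$$P=\{x'\in F(u)\cap B_2: D(x',\ep_1)>\lambda-\ep_1\}.$$
Fix a small $\rho>0$, and take $\ep_1<\rho/2$. Suppose first that $P$ lies
within $\rho$ of an affine space of dimension $d-1$. The points of
$F(u)\cap B_1$ within $2\ep_1$ of $P$ are then covered by $C\rho^{1-d}$ balls
of radius $\rho$, centered on $F(u)\cap B_1$. These satisfy (ii) for
$\rho=\rho(n,s)$ small. The other points are centers of balls of radius $\ep_1$
in $\BB(\lambda-\ep_1)$. This gives (iii).

Suppose instead that $P$ lies in no such neighborhood. We show that for $\ep_1$
small a multiple of $u$ is, after a rotation of $\Pi$, as close as we wish in
$B_2$ to some $p_\mu$ with $\mu\le D_1$. Take a sequence with $\ep_1\to0$,
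normalized on $\partial B_{10}$. A subsequence converges to a nonzero solution
$u_\infty$, and the numbers $\lambda$ converge to some $\mu\ge\frac32$. We also
obtain $d+1$ affinely independent points $x_l\in\Pi$ at which the frequency of
$u_\infty$ equals $\mu$ for all radii less than one. So
$(x-x_l)\cdot\nabla u_\infty=\mu u_\infty$ near $x_l$, and then in
$B_{10}\setminus\Pi$ by analyticity. Hence $u_\infty$ is homogeneous and
invariant along the $d$-plane through the $x_l$. This plane contains the
origin, because $\nabla u_\infty(0)=0$. So $u_\infty$ is a rotated multiple of
$p_\mu$. Theorem~\ref{thm:sheets} now gives (i) and (ii), once the balls are
doubled and centered on $F(u)\cap B_1$. The claim is proved.

Cover $F(u)\cap B_{1/2}$ by $C(n)$ balls in $\BB(D_1)$, and apply the claim
repeatedly to all the balls it produces. Give a ball of radius $r$, produced as
a member of $\BB(D_1-j\ep_1)$, the weight $(4C_1)^{-j}r^s$. The total weight is
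multiplied by at most $\frac34$ in each generation, and $j\le D_1/\ep_1$. So
$\sum r^s\le C(\frac34)^i$ over the balls of generation $i$. This bounds the
sum over all the discs. The points that lie on no disc are covered by the balls
of every generation, and so they form an $\HH^s$-null set.
\end{proof}

\begin{cor}\label{cor:curv}
Let $u$ be as in Theorem~\ref{thm:main}, and let $\II$ be the second
fundamental form of $\Reg(u)$. For every integer $l\ge0$ and every $0<p<1$,
$$\int_{\Reg(u)\cap B_{1/2}}|\nabla^l\II|^{p/(l+1)}\,d\HH^{n-2}
\le C(n,l,p,D_0).$$
\end{cor}

\begin{proof}
Apply the theorem with $k=l+2$ and $s=n-2-p$. Two $C^k$ hypersurfaces agree to
order $k$ at almost every point of their intersection. So
$|\nabla^l\II|\le Cr_j^{-l-1}$ almost everywhere on $\Reg(u)\cap\Sigma_j$, and
the integral is at most $C\sum r_j^{n-2-p}$.
\end{proof}

\subsection*{The exponents are optimal}
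We construct solutions that converge uniformly to $p_2$, with bounded
frequency, for which
$\int_{\Reg(u)\cap B_{1/2}}|\II|\,d\HH^{n-2}\to\infty$. So
Corollary~\ref{cor:curv} fails for $l=0$, $p=1$. By its proof,
Theorem~\ref{thm:main} fails for $s=n-3$, and the balls cannot be omitted from
Theorem~\ref{thm:sheets}. It is enough to take $n=3$ and then add variables on
which the solutions do not depend.

For a large integer $j$ let
$$H=x_2^2-x_3^2+e^{-3j}\cos(jx_1)\cosh(jx_3).$$
Let $u$ be the solution in $\{|z|<2\}$ which is $2\pi/j$-periodic in $x_1$ and
equals $H$ on $|z|=2$. By comparison, $H\le u\le H+e^{-3j}$. Hence $\Lambda(u)$
lies in $\Pi\cap\{H\le0\}$. This set is a union of disjoint compact islands,
one in each period. Since $H$ takes negative values on $\Pi$, $u$ is not
harmonic. So every island contains a point where $u_{x_3}<0$.

For $t>0$ let $u^t$ be the solution in $B_{3/2}$ with boundary values $u+t$.
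Then $u\le u^t\le u+t$. Fern\'andez-Real and Torres-Latorre \cite{FT} proved
that, for such an increasing family in $\real^3$, one has $F(u^t)=\Reg(u^t)$
for almost every $t$. Take such a $t<e^{-j}$, so small that $u^t_{x_3}<0$ at
some point of every island inside $B_{1/4}$. Since
$\Lambda(u^t)\subset\Lambda(u)$, each of these islands contains a smooth closed
curve of $F(u^t)$. Each such curve has total curvature at least $2\pi$, and
there are at least $cj$ of them. Finally, $u^t\to p_2$ uniformly in $B_{3/2}$
as $j\to\infty$, so that $D(0,1)\to2$.

\end{document}
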